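\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\PP}{\mathcal P}
\newcommand{\al}{\mathfrak a}
\newcommand{\hf}{\tfrac12}
\newcommand{\thf}{\tfrac32}
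\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title[Stability manifolds of Kleinian orbisurfaces]{Braid groups and stability manifolds for projective Kleinian orbisurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sS$ be the canonical stack of a projective surface with ADE singularities. We determine all Bridgeland stability conditions on $\sS$ for which the non-stacky points are stable. They form a contractible open set. After normalization, this set is the universal cover of a domain cut out by affine root hyperplanes and Le Potier functions. If the surface is irregular and contains no rational curve, it is the whole stability manifold.
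\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Bridgeland stability}
The stability conditions on a triangulated category form a complex manifold \cite{Bri07}. On a smooth projective surface, tilting produces stability conditions for which all skyscraper sheaves are stable \cite{Bri08,AB13}. These \emph{geometric} conditions are described by a Le Potier function \cite{FLZ,Dell}, and form a contractible set \cite{Rek}. For a Kleinian singularity, Bridgeland found a component of the stability manifold covering the complement of the affine root hyperplanes \cite{Bri09}.

Lim and Rota \cite{LR} linked the two pictures. On the canonical stack of a projective surface with one ADE point, they construct a family of stability conditions, and show that it lies where Bridgeland's walls meet. Related families were later built on resolutions \cite{Chou24,Vil} and on other stacky surfaces \cite{LS,BG26}; see also \cite{Chou26} for weak stability conditions. Existence, with the full support property, is by now known on all smooth projective varieties \cite{Li26,L+,Cheng}. The entire stability manifold is understood in far fewer cases, among them smooth surfaces with finite Albanese morphism \cite{FLZ,Rek} and certain fibred surfaces \cite{Fib26}.

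Here we go from a family to a classification. We allow any number of ADE points, find the exact range of all the parameters, cross all the walls coming from the stacky points, and determine the topology of the resulting space.

\subsection*{Notation and conventions}
The ground field is $\C$. We fix a projective surface $S$ with ADE singularities, its canonical stack $\sS$, and its minimal resolution $X\to S$, whose set of exceptional curves is $\sE$. For $I\subset\sE$, let $X\to S_I$ contract the curves in $I$, and let $\sS_I$ be the canonical stack of $S_I$. Thus $\sS_\emptyset=X$ and $\sS_\sE=\sS$. The fundamental cycle over a singular point $q\in S_I$ is $C_q$.

The McKay correspondence identifies the derived category of each $\sS_I$ with $\sD\coloneqq D^b(\Coh X)$. Chern characters are computed on $X$, and the real ample cone $\Amp(S_I)$ is viewed inside $\NS(X)_\R$. We write $\Lambda$ for the numerical Grothendieck group, and $v\in\Lambda$ for the class of a point of $X$. The manifold $\Stab(\sS)$ consists of the stability conditions $\sigma=(Z,\PP)$ with the support property on $\Lambda$.

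\subsection*{Summary of results}
Every homomorphism $Z\colon\Lambda\to\C$ with $Z(v)=-1$ is of the form
\[
Z_{B,\omega,w}=-\ch_2+(B+i\omega)\cdot\ch_1+\,w\rk,\qquad B,\omega\in\NS(X)_\R,\ w\in\C .
\]
For $\omega\in\Amp(S_I)$ put $\mu=\omega\cdot\ch_1/\rk$, and let $\Coh^b(\sS_I)$ be the tilt of $\Coh(\sS_I)$ at slope $b$. Define an alcove and a Le Potier function by
\begin{gather*}
\al_I=\{B\mid B\cdot\Gamma<0\text{ for }\Gamma\in I,\ B\cdot C_q>-1\text{ for all singular }q\in S_I\},\\
\Phi_I(B,\omega,b)=\inf_{\epsilon>0}\ \sup_{|\mu(F)-b|\le\epsilon}\frac{\ch_2(F)-B\cdot\ch_1(F)}{\rk F},
\end{gather*}
where $F$ ranges over the $\mu$-semistable torsion-free sheaves on $\sS_I$. Set
\[
\Omega_I=\{Z_{B,\omega,w}\mid \omega\in\Amp(S_I),\ B\in\al_I,\ \re w>\Phi_I(B,\omega,-\im w)\}.
\]
Let $\Br$ be the group generated by the spherical twists along the simple sheaves at the stacky points of $\sS$. It acts on $\Lambda$ through a product $W$ of affine Weyl groups. Put $\Omega=W\cdot\bigcup_I\Omega_I$.

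Let $\Stab^\circ(\sS)$ be the set of stability conditions for which $\sO_x$ is stable for every non-stacky point $x\in\sS$. Nothing is required at the stacky points. Let $\sN\subset\Stab^\circ(\sS)$ be the subset where these $\sO_x$ have phase $1$ and $Z(v)=-1$.

\begin{thm}\label{thm_main}
The set $\Stab^\circ(\sS)$ is open in $\Stab(\sS)$ and isomorphic to $\C\times\sN$. Moreover:
\begin{enumerate}[(i)]
\item $\sN$ consists exactly of the $\Br$-translates of the pairs
\[
\bigl(Z_{B,\omega,w},\,\Coh^{-\im w}(\sS_I)\bigr),\qquad I\subset\sE,\quad Z_{B,\omega,w}\in\Omega_I;
\]
\item $\sN$ is contractible, and the central charge map $\sN\to\Omega$ is the universal covering;
\item $\Br$ is the deck group of $\sN\to\Omega/W$, and is the product of the affine braid groups of the singular points.
\end{enumerate}
\end{thm}

For a large class of orbisurfaces there are no other stability conditions.

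\begin{thm}\label{thm_irregular}
If $H^1(S,\sO_S)\ne0$ and $S$ contains no rational curve, then $\Stab(\sS)=\Stab^\circ(\sS)$. In particular, $\Stab(\sS)=\Stab(X)$ is connected and contractible.
\end{thm}

This applies whenever $S$ is finite over an abelian variety. Double covers of an abelian surface, branched along curves with simple singularities, give examples of every ADE type.

The stability conditions of \cite{LR} belong to the stratum $I=\sE$ of Theorem \ref{thm_main}(i), with $B$ moving on a line. Their parameter $\gamma$ ranges over $(0,\frac1{N-1})$, where $N$ is the order of the stabilizer. Corollary \ref{cor_LR} shows that the exact range is $(-1,\frac1{N-1})$, and replaces their inequalities on $w$ by one necessary and sufficient condition.

Section \ref{sec_construction} constructs the stability conditions in (i) directly for real parameters. Section \ref{sec_local} shows that the stability manifold of the category supported at one Kleinian point is connected and contractible. In Section \ref{sec_global} we prove that every $\sigma\in\sN$ restricts to these local categories, and is determined by its restrictions and its central charge. The two theorems follow.

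\begin{remark}
The local statement of Section \ref{sec_local} is due to Ishii, Ueda and Uehara in type $A$ \cite{IUU}. We know of no published proof in types $D$ and $E$, so we include one for all types. It draws on Shimpi's description of the tilts of perverse sheaves through partial contractions \cite{Shi}, and on the Garside-theoretic ideas of \cite{Bes,BT}. It does not use the $K(\pi,1)$ theorem for affine Artin groups \cite{PS}. The proof of Theorem \ref{thm_irregular} develops the $\Pic^0$-invariance argument of \cite{FLZ}.
\end{remark}

\begin{remark}
In general $\Stab^\circ(\sS)$ is smaller than $\Stab(\sS)$, as K3 surfaces show \cite{Bri08}, and we do not describe its complement. We bound the functions $\Phi_I$ explicitly, but do not compute them.
\end{remark}

\section{Preliminaries}

\subsection{The derived McKay correspondence}
We use the following facts \cite{BKR,VdB}, in the conventions of \cite[\S2.2]{LR}. The equivalence $D^b(\Coh\sS_I)\simeq\sD$ is linear over $S_I$, and is the identity over the smooth locus. It preserves the structure sheaf, and takes vector bundles on $\sS_I$ to vector bundles on $X$. It identifies $\Coh(\sS_I)$ with the tilt $\langle F_I[1],T_I\rangle$ of $\Coh X$, where $T_I$ consists of the sheaves whose first higher direct image on $S_I$ vanishes.

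The simple sheaves on $\sS_I$ are the $\sO_y$ at smooth points of $S_I$, and the $\sO_q\otimes\rho$ at singular points $q$, with $\rho$ an irreducible representation of the stabilizer. On $X$, the latter are $\omega_{C_q}[1]$ and the $\sO_\Gamma(-1)$ for $\Gamma$ over $q$. We have $v=\sum_\rho\dim\rho\,[\sO_q\otimes\rho]$. Hence $Z_{B,\omega,w}$ is real and negative on all simple sheaves if and only if $\omega\in\NS(S_I)_\R$ and $B\in\al_I$.

For a closed point $q\in S_I$, let $\sD_q\subset\sD$ consist of the objects supported over $q$. Distinct points of $S_I$ give orthogonal subcategories. If $q$ is smooth, an object of $\sD_q$ without negative self-extensions is a shifted sheaf, because any two non-zero sheaves supported at $q$ have a non-zero morphism between them. If its endomorphisms are also scalar, it is a shift of $\sO_q$.

\subsection{Background on Bridgeland stability}
The central charge map is a local homeomorphism \cite{Bri07}. We also use three standard facts.
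\begin{enumerate}
\item[(F1)] The heart $\PP(0,1]$ is constant along a path on which $\im Z$ is constant \cite{Bay}.
\item[(F2)] The $\sigma$-stable objects of a given primitive class all remain stable in a neighbourhood of $\sigma$ \cite[\S9]{Bri08}.
\item[(F3)] A stability function on a heart has Harder--Narasimhan (HN) filtrations if, for each object $E$ and $c\in\R$, the subobjects $F\subset E$ with $\re Z(F)\le c$ have finitely many classes. This finiteness holds for every stability condition \cite[\S\S3--4]{Bay}.
\end{enumerate}
An \emph{aisle} is the subcategory $V=\sD^{\le0}$ of a bounded t-structure; its right orthogonal is $V^\perp$. If $A$ is its heart, the aisles between $V$ and $V[-1]$ correspond to torsion pairs $(T,F)$ in $A$. The aisle is $\langle V,T[-1]\rangle$, and its heart is $\langle F,T[-1]\rangle$.

\begin{lemma}\label{lem_unique}
Let $V_1,V_2$ be aisles between $V$ and $V[-1]$. If some $Z$ is a stability function on both hearts, then $V_1=V_2$.
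\end{lemma}

\begin{proof}
The image $E$ of a morphism from $T_1$ to $F_2$ lies in $T_1\cap F_2$. If $E\ne0$, then $Z(E)$ and $-Z(E)$ both have phase in $(0,1]$, which is absurd. So $T_1\subset T_2$, and symmetrically $T_2\subset T_1$.
\end{proof}

\subsection{Bridgeland's covering theorem}
Let $p$ be a singular point of $S$, or of some $S_I$. The category $\sD_p$ is $2$-Calabi--Yau. The group $K(\sD_p)\subset\Lambda$ is an affine root lattice with imaginary root $v$. The simple sheaves at $p$ are spherical, and their twists \cite{ST} generate a group $\Br_p$ of autoequivalences of $\sD$, which are the identity away from $p$. The induced reflections of $\Lambda$ satisfy the Coxeter relations, so they generate the affine Weyl group $W_p$. It acts freely on
\[
\Omega_p=\{Z\colon K(\sD_p)\to\C\mid Z(v)=-1,\ Z(\alpha)\neq0\text{ for all real roots }\alpha\}.
\]
A heart in $\sD_p$, or its aisle, is \emph{standard} if it is a $\Br_p$-translate of the finite length heart of sheaves supported at the stacky point $p$. Let $\sN_p$ be the set of stability conditions on $\sD_p$ such that $Z(v)=-1$ and $\PP(\hf,\thf]$ is standard. The following is the normalized form of \cite[Theorem 1.3, Lemmas 3.5 and 3.6]{Bri09}.

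\begin{thm}[Bridgeland]\label{thm_Bri}
The tilt of a standard heart at a simple object is standard. The set $\sN_p$ is a connected component of the locus $Z(v)=-1$ in $\Stab(\sD_p)$, and $\sN_p\to\Omega_p$ is a covering. The group $\Br_p$ acts transitively on the fibres over $\Omega_p/W_p$. The group $\pi_1(\Omega_p/W_p)$ is the affine braid group, and its generators act by the generating twists.
\end{thm}

\section{Construction of stability conditions}\label{sec_construction}

Fix $I\subset\sE$. In this section, sheaves are sheaves on $\sS_I$. A stability condition with $Z(v)=-1$ is of \emph{type $I$} if all simple sheaves are stable of phase $1$. We write $Z=Z_{B,\omega,w}$ and $b=-\im w$, so that $\im Z=(\mu-b)\rk$ on sheaves of positive rank. The heart $\Coh^b(\sS_I)$ is $\langle F^b[1],T^b\rangle$. Here $T^b$ is generated by the torsion sheaves and the semistable sheaves of slope $>b$, and $F^b$ by the semistable sheaves of slope $\le b$.

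\begin{thm}\label{thm_typeI}
The stability conditions of type $I$ are exactly the pairs $(Z,\Coh^b(\sS_I))$ with $Z\in\Omega_I$.
\end{thm}

For $I=\emptyset$ this is known \cite{FLZ,Dell}.

\subsection{A Bogomolov--Gieseker inequality}
Fix a norm on $\Lambda_\R$. The symbol $\lesssim$ denotes an inequality up to a positive factor which does not depend on the objects involved.

\begin{lemma}\label{lem_BG}
Let $\omega\in\Amp(S_I)$ and $B\in\al_I$. Every $\mu$-semistable torsion-free sheaf $F$ satisfies
\begin{equation}\label{eq_BG}
\frac{\ch_2(F)-B\cdot\ch_1(F)}{\rk F}\le\frac{(\mu(F)-\omega\cdot B)^2}{2\omega^2}-\frac{B^2}2 .
\end{equation}
Given $\kappa>0$, there is a constant $c$ such that $\|F\|\lesssim\re Z(F)+c\rk F$ for all such $F$ with $|\mu(F)-b|\le\kappa$.
\end{lemma}

\begin{proof}
The double dual $F^{**}$ is a vector bundle on $\sS_I$, hence on $X$. It is $\omega$-semistable on $X$, since ranks and degrees of subsheaves can be computed over the smooth locus of $S_I$. Bogomolov's inequality holds for every non-zero real nef class \cite[Theorem 5.1]{GKP}. Put $r=\rk F$ and $\xi=\ch_1(F^{**})/r-B$, and let $\ell$ be the length of $F^{**}/F$. As $B\in\al_I$, the function $\ch_2-B\cdot\ch_1$ has a positive minimum $c_0$ on simple sheaves. Therefore
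\[
\ch_2(F)-B\cdot\ch_1(F)\le\tfrac r2(\xi^2-B^2)-c_0\ell .
\]
The Hodge index theorem gives \eqref{eq_BG}. If $\omega\cdot\xi$ is bounded, it also gives $\|\xi\|\lesssim c'-\xi^2$ for some constant $c'$. So $r+r\|\xi\|+\ell\lesssim\re Z(F)+cr$ for large $c$. This bounds $\rk F$ and $\ch_1(F)$, and then also $\ch_2(F)$.
\end{proof}

\subsection{Necessity of the conditions}
We follow \cite[\S10]{Bri08}. Let $\sigma$ be of type $I$, with heart $\sA$. Then $\omega\in\NS(S_I)_\R$ and $B\in\al_I$.

Let $E\in\sA$ be stable and not a simple sheaf. By Serre duality, $\Hom(E,F[j])=0$ for all simple sheaves $F$ and $j\ne0,1$. The same holds for $j=0$ if $E$ has phase $1$. So $E$ is locally a complex of vector bundles in degrees $-1,0$, and is a vector bundle shifted by $1$ if its phase is $1$. Thus $\sA=\langle F'[1],T'\rangle$ for a torsion pair $(T',F')$ in $\Coh(\sS_I)$. The class $T'$ contains all torsion sheaves, and its objects with $\im Z=0$ have dimension zero. In particular $\omega$ is nef.

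By (F2), being of type $I$ is an open condition among stability conditions with $Z(v)=-1$ and $\omega\in\NS(S_I)_\R$. Hence $\omega$ is ample. Now $\im Z>0$ on non-zero torsion-free quotients of objects of $T'$, and $\im Z\le0$ on subsheaves of objects of $F'$. So $T'\subset T^b$ and $F'\subset F^b$, that is, $\sA=\Coh^b(\sS_I)$.

The same conclusion holds after a small change of $w$. So there is $\epsilon>0$ such that, for any semistable $F$ with $|\mu(F)-b|\le\epsilon$, the object $F[1]$ has phase $1$ for the parameter $\re w-\epsilon-i\mu(F)$. This gives
\begin{equation}\label{eq_eps}
\re Z(F)\ge\epsilon\rk F\quad\text{for all $\mu$-semistable $F$ with }|\mu(F)-b|\le\epsilon .
\end{equation}
The existence of such an $\epsilon$ is equivalent to $\re w>\Phi_I(B,\omega,b)$.

\subsection{Support property}
Conversely, let $Z\in\Omega_I$ and $\sA=\Coh^b(\sS_I)$, and fix $\epsilon$ as in \eqref{eq_eps}. An object of $\sA$ with $\im Z=0$ is an extension of a zero-dimensional sheaf by $F[1]$, with $F$ zero or semistable of slope $b$. It follows that $Z$ is a stability function, and that simple sheaves are simple in $\sA$.

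For $E\in\sA$, define
\[
s(E)=\sup_{F\subset E}\bigl(-\re Z(F)\bigr),\qquad s'(E)=\sup_{E\twoheadrightarrow Q}\re Z(Q)=s(E)+\re Z(E),
\]
and $m(E)=\im Z(E)+s(E)+s'(E)$. The three terms are non-negative. We have $|Z(E)|\le m(E)$, and $m(E)\le2|Z(E)|$ if $E$ is semistable.

\begin{lemma}\label{lem_finite}
The number $m(E)$ is finite.
\end{lemma}

\begin{proof}
By \eqref{eq_eps} and \eqref{eq_BG}, a $\mu$-semistable torsion-free sheaf with $|\im Z|=d$ has $-\re Z\lesssim d+d^2$. Indeed, if $|\mu-b|>\epsilon$, its rank is at most $d/\epsilon$. Summing over HN factors, the same bound holds for all torsion-free sheaves in $T^b$ or $F^b$.

Also, $-\re Z$ is bounded above on the subsheaves of a fixed torsion sheaf. This property is preserved by extensions, and is clear in dimension zero. It holds for a pure sheaf of generic length one on an integral curve, since its non-zero subsheaves have finite colength.

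Now let $0\to F\to E\to Q\to0$ be exact in $\sA$, and let $P\in T^b$ be the image of $H^0(F)\to H^0(E)$. Then $[F]=[P]+[H^{-1}Q]-[H^{-1}E]$. Both $P$ and $H^{-1}Q$ have $|\im Z|\le\im Z(E)$, and the torsion of $P$ lies in that of $H^0E$. So $-\re Z(F)$ is bounded above.
\end{proof}

\begin{proposition}\label{prop_support}
We have $\|E\|\lesssim m(E)$ for all $E\in\sA$.
\end{proposition}

\begin{proof}
Write $m=m(E)$.

\emph{Step 1: the rank.} The slope HN factors of $H^{-1}E$ and $H^0E$ with $|\mu-b|>\epsilon$ have total rank at most $\im Z(E)/\epsilon$. The remaining factors form a subobject $F[1]$ and a quotient $Q$ of $E$. By \eqref{eq_eps}, $\epsilon\rk F\le s(E)$ and $\epsilon\rk Q\le s'(E)$. Thus $\rk H^{-1}E+\rk H^0E\lesssim m$.

\emph{Step 2: a reduction.} Choose very ample curves $H_j\subset S_I$, each containing all singular points, whose classes form a basis of $\NS(S_I)_\R$ in which $\omega$ has positive coordinates. Let $\kappa>\max_j\omega\cdot H_j$. The slope HN factors with $|\mu-b|\le\kappa$ form a subobject $E_-$ and a quotient $E_+$ of $E$. By Lemma \ref{lem_BG} and Step 1, $\|E_\pm\|\lesssim m$. So $E'=\ker(E\to E_+)/E_-$ has $|Z(E')|\lesssim m$ and $s(E')\le s(E)+|Z(E_-)|\lesssim m$. Replacing $E$ by $E'$, we may assume that $E(\pm H_j)\in\sA$ for all $j$.

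\emph{Step 3: the classes from $S_I$.} Let $H=H_j$. The cone of $E(-H)\to E$ has cohomology sheaves $K$ in degree $-1$ and $Q=(H^0E)|_H$ in degree $0$. They are torsion, so they are the kernel and cokernel of this map in $\sA$. Likewise $K(H)$ is the kernel of $E\to E(H)$. Hence
\[
\re Z(Q)\le m,\qquad \re Z(K)\ge\re Z(K(H))\ge-m .
\]
On the other hand, Step 1 gives
\begin{equation}\label{eq_restrict}
\re Z(Q)-\re Z(K)=-H\cdot\ch_1(E)+O(m).
\end{equation}
So $-H_j\cdot\ch_1(E)\lesssim m$ for all $j$. Since $|\omega\cdot\ch_1(E)|\lesssim m$, we get $|H_j\cdot\ch_1(E)|\lesssim m$.

\emph{Step 4: the exceptional classes.} Now \eqref{eq_restrict} gives $-\re Z(Q)\lesssim m$. Let $Q_0\subset Q$ be the maximal zero-dimensional subsheaf, and $\bar Q=Q/Q_0$. As $\re Z(\bar Q)\le m$, the length of $Q_0$ is $\lesssim m$. Fix a very ample curve $H'$ through the singular points, with no component in common with $H$. Then
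\[
-Z(\bar Q|_{H'})=H'\cdot\ch_1(Q)\lesssim\omega\cdot\ch_1(Q)\le(\omega\cdot H)\rk H^0E+\im Z(E)\lesssim m .
\]
So $Q|_{H'}$ has length $\lesssim m$.

Let $F=\sO_q\otimes\rho$ be simple. Every map $E\to F$ factors through $Q|_{H'}$, so $\hom(E,F)\lesssim m$. Since $F$ is simple in $\sA$, the map $\Hom(F,E)\otimes F\to E$ is injective, so $\hom(F,E)\lesssim m$. By Serre duality, $\chi(E,F)\le\hom(E,F)+\hom(F,E)\lesssim m$. The identity $\sum_\rho\dim\rho\,\chi(E,\sO_q\otimes\rho)=\rk E$ makes this bound two-sided. For $\Gamma\in I$ we obtain $|\Gamma\cdot\ch_1(E)|=|\chi(E,\sO_\Gamma(-1))|\lesssim m$.

We have bounded $\rk E$ and $\ch_1(E)$. Finally $|Z(E)|\le m$ bounds $\ch_2(E)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_typeI}]
If $F\subset E$ and $\re Z(F)\le c$, then $m(F)\le\im Z(E)+2s(E)+c$. By Lemma \ref{lem_finite} and Proposition \ref{prop_support}, such $F$ have finitely many classes. So HN filtrations exist by (F3). For semistable objects, Proposition \ref{prop_support} is the support property.
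\end{proof}

\section{Stability conditions at a Kleinian point}\label{sec_local}

\begin{thm}\label{thm_local}
Let $p$ be a singular point. Every stability condition on $\sD_p$ with $Z(v)=-1$ lies in $\sN_p[2k]$ for some $k\in\Z$, and $\sN_p$ is contractible.
\end{thm}

In this section $\sE$ denotes the set of curves over $p$. For $I\subset\sE$, let $Y_I$ be the fibre of $S_I$ over $p$, let $\sB_I=\Coh(\sS_I)\cap\sD_p$, and let $V_I\subset\sD_p$ be its aisle. The standard aisles are the translates of $V_\sE$.

A stable object $E\in\sD_p$ has $\chi(E,E)\le2$, so its class is a real root or a multiple of $v$. There are finitely many real roots modulo $v$. Hence, if $Z(v)=-1$, the phases of stable objects accumulate only at integers. The shears $Z\mapsto Z+a\im Z$, $a\in\R$, preserve the component $\sN_p$. It follows that for $\sigma\in\sN_p$ and $0<t<1$, both $\PP(>t)$ and $\PP(\ge t)$ are standard.

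\subsection{Chambers}
Say that $\sigma\in\sN_p$ is of \emph{type $I$} if $\PP(0,1]=\sB_I$ and $Z=-\ch_2+(B+i\omega)\cdot\ch_1$, where
\begin{equation}\label{eq_type}
B\in\al_I,\qquad\omega\cdot\Gamma=0\ \ (\Gamma\in I),\qquad\omega\cdot\Gamma>0\ \ (\Gamma\in\sE\setminus I).
\end{equation}

\begin{lemma}\label{lem_chambers}
Every $(B,\omega)$ as in \eqref{eq_type} comes from a point of $\sN_p$ of type $I$. Every point of $\sN_p$ is a $\Br_p$-translate of one of these, for some $I$.
\end{lemma}

\begin{proof}
Suppose first that $B\in\al_\sE$, and let $\sigma$ have charge $Z$ and $\PP(\hf,\thf)=\sB_\sE$. The simple objects of $\sB_\sE$ have $\sB_I$-cohomology in degrees $-1,0$. So $\sB_\sE=\langle F[1],T\rangle$ for a torsion pair $(T,F)$ in $\sB_I$. The simple objects of $\sB_I$ lie in $\sB_\sE$; for $\omega_{C_q}[1]$, use that $\omega_{C_q}\subset\omega_{C_p}$. So $F$ contains no non-zero zero-dimensional sheaf. Thus $\im Z<0$ on the non-zero objects of $F[1]$, while $\im Z\ge0$ on $T$. This means that $\PP(0,1]=\sB_I$. For general $B$ in the convex set $\al_I\supset\al_\sE$, lift a segment using Theorem \ref{thm_Bri}, and apply (F1).

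Given any point of $\Omega_p$, use $W_p$ to make $\omega$ dominant, and then the groups $W_q$, for the singular points $q\in Y_I$, to move $B$ into $\al_I$. The last assertion now follows from Theorem \ref{thm_Bri}.
\end{proof}

We note two consequences. First, tensoring by a line bundle on $X$ preserves the conditions of type $\emptyset$. So it preserves $\sN_p$ and the set of standard aisles. Second, $\Br_q\subset\Br_p$ for each singular $q\in Y_I$. Indeed, a simple sheaf at $q$ is stable for a condition of type $I$, and its phase becomes non-integral after a small deformation. It is then, up to shift, simple in a standard heart, so its twist is conjugate to a generator of $\Br_p$.

Let $\Pi$ be the set of objects $g(\sO_y)$, with $g\in\Br_p$ and $y\in X$ over $p$.

\begin{lemma}\label{lem_level}
Let $x\in\Pi$, and let $V,V'$ be standard aisles.
\begin{enumerate}[(a)]
\item $\Hom(L,x)\neq0$ for each line bundle $L$ on $X$, and $H^0_A(x)\ne0$ for each standard heart $A$.
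\item $V\not\subset V'[1]$.
\item $gV_I\not\subset V'$ for all $g\in\Br_p$ and $I\ne\sE$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The space $\Hom(g^{-1}L,\sO_y)$ is non-zero for general $y\in X$, hence for all $y$ by semicontinuity. For the second claim we may take $A=\sB_\sE$, and then $\Hom(\sO,x)=\Hom(\sO,H^0_A(x))$.

(b) The aisle $V$ contains an element of $\Pi$, and $V'[1]$ does not.

(c) We may take $g=1$. For $\Gamma\notin I$ and general $y_i\in\Gamma$, the triangle $\sO_\Gamma(-n)\to\sO_\Gamma\to\bigoplus_{i=1}^n\sO_{y_i}$ lies in $V_I$. Suppose that $V_I\subset V'$, and let $A$ be the heart of $V'$. Then $H^0_A(\sO_\Gamma)$ surjects onto $\bigoplus H^0_A(\sO_{y_i})$. By (a), its length is at least $n$ for every $n$, which is absurd.
\end{proof}

\subsection{Pre-aisles}
A \emph{pre-aisle} is a strictly full additive subcategory $U\subset\sD_p$ closed under extensions and under $[1]$. It is \emph{bounded} if $V_\sE[k]\subset U\subset V_\sE[-k]$ for some $k$. It is \emph{admissible} if, in addition, it is generated by finitely many objects. It is \emph{normalized} if $U$ contains a standard aisle and $U[1]$ does not. By Lemma \ref{lem_level}(b), standard aisles are normalized, and every bounded pre-aisle has a unique normalized shift.

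Suppose that $U$ contains an aisle $V$ with heart $A$. Then $E\in U$ if and only if $\tau^{>0}E\in U$. The subcategory $A\cap U[1]$ is closed under extensions and quotients in $A$, and it is zero only if $U=V$.

\begin{lemma}\label{lem_dichotomy}
Let $U$ be a bounded pre-aisle containing a standard aisle $V$. Either $U$ is standard, or $V\subset gV_I\subset U$ for some $g\in\Br_p$ and $I\ne\sE$. In particular, a pre-aisle between two standard aisles is standard.
\end{lemma}

\begin{proof}
The pre-aisles $U_k=U\cap V[-k]$ satisfy $U_0=V$ and $U_k\subset U_{k+1}\subset U_k[-1]$, and eventually equal $U$. So we may assume that $U\subset V[-1]$.

If a standard aisle is strictly contained in $U$, its heart has a simple object in $U[1]$. Tilting at this object gives a larger standard aisle inside $U$. So if $U$ is not standard, there are standard aisles $V=V^0\subsetneq V^1\subsetneq\dots\subset U$. They correspond to torsion classes $T_k$ in the heart $A$ of $V$.

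Let $\theta_k\colon K(\sD_p)\to\Z$ take the value $1$ on the simple objects of the heart of $V^k$. Then $T_k$ consists of the objects of $A$ with $\theta_k<0$ on all non-zero quotients. So the $\theta_k$ are distinct, while $\theta_k(v)$ is constant. A subsequence of $\theta_k/\|\theta_k\|$ therefore converges to some $\theta\neq0$ with $\theta(v)=0$.

Choose $\sigma\in\sN_p$ with $\PP(\hf,\thf)=A$ and $\im Z=\theta$. An object of $\PP(1,\thf)$ has $\theta<0$ on its non-zero quotients. These have finitely many classes, so the object lies in some $T_k$. Hence $V\subset\PP(>0)\subset U$. By Lemma \ref{lem_chambers}, $\PP(>0)=gV_I$, and $I\ne\sE$ because $\theta\neq0$. The last assertion follows from Lemma \ref{lem_level}(c).
\end{proof}

\begin{definition}
A pre-aisle $U$ is in \emph{normal form $(I,R)$} if $V_I\subset U$ and:
\begin{enumerate}[(1)]
\item $R\subsetneq Y_I$ is closed and contains no singular point of $S_I$;
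\item $R$ is the union of the supports of the sheaves in $\sB_I\cap U[1]$;
\item for $E\in U$ and $i>0$, the sheaf $H^i(E)\in\sB_I$ is supported on $R$.
\end{enumerate}
Supports are understood to include generic points.
\end{definition}

\begin{proposition}\label{prop_normal}
Let $U$ be admissible and normalized, with $V_I\subset U$. Then there are $I'\subset I$ and $h\in\prod_q\Br_q$, the product being over the singular points of $S_I$ in $Y_I$, such that $h^{-1}U$ is in normal form $(I',R)$ for some $R$. Moreover, $I'=\sE$ if and only if $U$ is standard.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $q\in Y_I$ be a singular point. Apply Lemma \ref{lem_dichotomy} to $U\cap\sD_q$. We get $h\in\Br_q$ and $I'\subset I$, differing from $I$ only over $q$, such that $V'=hV_{I'}$ satisfies
\[
V_I\cap\sD_q\subset V'\cap\sD_q\subset U\cap\sD_q .
\]
Either $I'\neq I$, or the second inclusion is an equality.

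The t-structures $V_I$ and $V'$ restrict to $\sD_q$ and agree away from $q$. If $E\in V_I$, then $\tau_{V'}^{>0}E$ lies in $\sD_q\cap V'^\perp\subset V_I^\perp$, so it vanishes. Thus $V_I\subset V'$. If $E\in V'$, then $\tau^{>0}_{V_I}E\in V'\cap\sD_q\subset U$. Thus $V'\subset U$.

Replace $(U,I)$ by $(h^{-1}U,I')$ and repeat. Changes at different points do not interfere, and $I$ shrinks only finitely often. So we may assume that $U\cap\sD_q=V_I\cap\sD_q$ for all singular $q$. Let $T=\sB_I\cap U[1]$, and define $R$ by (2). As $T$ is closed under quotients, $R$ contains no singular point, and $T$ contains every zero-dimensional sheaf supported in $R$.

\emph{Step 2.} We prove (3) by induction on the top degree of $E$. We may assume that $E=\tau^{>0}E$. Put $M=H^1(E)$ and $Q=\tau^{\ge2}E$, so that there is a triangle
\[
M[-1]\to E\to Q\to M .
\]
We have $Q[1]=\tau^{>0}(E[1])\in U$. By induction, $Q$ is supported on a closed set $R_0\subset R$.

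Let $j$ be the inclusion of the complement of $R_0$. Since $\dim M\le1$, we have $\mathbf Rj_*j^*M=j_*j^*M$. So the composite $Q\to M\to j_*j^*M$ vanishes. As $Q$ is perfect, $Q\to M\to G$ already vanishes for some coherent $G\subset j_*j^*M$ containing the image of $M$. The kernel and cokernel of $M\to G$ are supported on $R_0$. The cokernel has dimension zero, so it lies in $T$.

The map $M[-1]\to G[-1]$ now extends to $E\to G[-1]$. The cone of this extension is an extension of $Q[1]$ by $\operatorname{cone}(M\to G)[-1]$, and both lie in $U$. Hence $G[-1]\in U$, that is, $G\in T$. So $M$ is supported on $R$.

\emph{Step 3.} By (3), $R$ is the union of the supports of the $H^{>0}$ of finitely many generators of $U$. So it is closed. Every curve $\Gamma\subset R$ carries a line bundle in $T$, obtained as a quotient of a sheaf in $T$. Taking extensions by points, we get
\begin{equation}\label{eq_positive}
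\sO_\Gamma(n)\in T\quad\text{for }\Gamma\subset R\text{ and }n\gg0 .
\end{equation}
Suppose that $R=Y_I$. Then $I=\emptyset$. For $L$ sufficiently ample, $U[1]$ contains all the $L\otimes\sO_\Gamma(-1)$, as well as $L\otimes\omega_{C_p}[1]$. So it contains the standard aisle $L\otimes V_\sE$, contrary to normalization. This proves (1).

If $I=\sE$, then $R=\emptyset$ and $U=V_\sE$. Otherwise $U$ is not standard, by Lemma \ref{lem_level}(c).
\end{proof}

The normal form involves choices. The next notion does not. Call $x\in\Pi$ a \emph{point of $U$} if $x\in U$, $\Hom(U[1],x)=0$, and every non-zero map $E\to x$ with $E\in U$ has its cone in $U[1]$.

\begin{lemma}\label{lem_points}
If $U$ is in normal form $(I,R)$, its points are the sheaves $\sO_y$ with $y\in Y_I\setminus R$ a smooth point of $S_I$.
\end{lemma}

\begin{proof}
Near such a $y$, every $E\in U$ lies in degrees $\le0$. So $\Hom(E[1],\sO_y)=0$. A non-zero map $E\to\sO_y$ is surjective on $H^0$. Its fibre therefore has the same $\tau^{>0}$ as $E$, and lies in $U$.

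Conversely, let $x$ be a point of $U$. It lies in degrees $\ge0$, and is a sheaf away from $R$. As its class is $v$, its support contains no curve outside $R$. The support is connected, so it is either a single point outside $R$ or a subset of $R$.

In the first case, let $F\subset x$ be a simple subsheaf. Then $x/F\in U[1]$, so $x/F=0$ by (2). Thus $x$ is a simple sheaf of class $v$, as required.

In the second case, take an infinitesimal neighbourhood $R'$ of $R$ on which $H^0(x)$ is supported. Every map $L\to x$ from a line bundle factors through $L|_{R'}$. For $L$ sufficiently ample, $L|_{R'}\in U[1]$ by \eqref{eq_positive} and d\'evissage. So $\Hom(L,x)=0$, contradicting Lemma \ref{lem_level}(a).
\end{proof}

\begin{corollary}\label{cor_connected}
Every finite length heart in $\sD_p$ is a shift of a standard heart, and the first assertion of Theorem \ref{thm_local} holds.
\end{corollary}

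\begin{proof}
Such a heart has finitely many simple objects, so its aisle $U$ is admissible. Normalize it. Points of $U$ are simple in the heart, so there are finitely many. By Proposition \ref{prop_normal} and Lemma \ref{lem_points}, $U$ is standard.

If $Z(v)=-1$, the phases do not accumulate at $\hf$, so $\PP(\hf,\thf]$ has finite length. The shift is even, because $v$ is a positive combination of the simple classes of any standard heart.
\end{proof}

\subsection{Two families of contractible sets}
For standard aisles $V\subset V'\subset V[-1]$, put
\[
N[V,V']=\{\sigma\in\sN_p\mid V\subset\PP(>\hf),\ \PP(\ge\hf)\subset V'\}.
\]
This set is open, as $V$ and $V'^\perp$ are finitely generated. By Lemma \ref{lem_unique}, the central charge map is an open embedding on it.

\begin{lemma}\label{lem_interval}
The set $N[V,V']$ is contractible.
\end{lemma}

\begin{proof}
Let $(T,F)$ be the torsion pair defined by $V'$ in the heart $A$ of $V$. Let $\Theta$ be the convex set of real functionals $\theta$ with $\theta(v)=1$ and $\theta>0$ on the non-zero objects of $F$. For $\sigma\in N[V,V']$ we have $F\subset\PP(\hf,\thf)$, so $\theta=-\re Z$ lies in $\Theta$.

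Since $A\subset\PP(\hf,\frac52)$, the aisles $\PP(>\hf)$ and $\PP(\ge\hf)$ depend only on $\theta$. Their torsion classes consist of the objects of $A$ with $\theta<0$, respectively $\theta\le0$, on all non-zero quotients. So the fibres of $N[V,V']\to\Theta$ are convex, and it suffices to find a continuous section.

Fix $\theta_0$ positive on the simple objects of $A$, with $\theta_0(v)=1$. For $\theta\in\Theta$, let $\tau$ have $\PP_\tau(\hf,\thf)=A$ and charge $-\theta_0+i(\theta-\theta_0)$. Shear it to $\sigma$ with charge $-\theta+i(\theta-\theta_0)$. Then $\PP_\sigma(>\hf)=\PP_\tau(>\frac14)\supset V$, and $\PP_\sigma(\ge\hf)=\PP_\tau(\ge\frac14)$. Objects of $\PP_\tau[\frac54,\thf)$ have $\theta\le0$ on all quotients, so they lie in $T$. Thus $\sigma\in N[V,V']$.
\end{proof}

For $\Gamma\in\sE$, let $N(\Gamma)$ be the set of $\sigma\in\sN_p$ such that $\sO_y\in\PP(\hf,\thf)$ for infinitely many $y\in\Gamma$. The condition on $\sO_y$ says that $\Hom(\PP(\ge\thf),\sO_y)=0=\Hom(\sO_y,\PP(\le\hf))$. Both subcategories are finitely generated. So $\sigma\in N(\Gamma)$ if and only if, at the generic point of $\Gamma$,
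\begin{equation}\label{eq_generic}
\PP(\ge\hf)\text{ lies in degrees }\le0,\quad\text{and}\quad\PP(\le\hf)\text{ lies in degrees }\ge0 .
\end{equation}
These two subcategories can only shrink under small deformations, so $N(\Gamma)$ is open. For non-empty $J\subset\sE$, put $N(J)=\bigcap_{\Gamma\in J}N(\Gamma)$.

\begin{lemma}\label{lem_parabolic}
Let $I=\sE\setminus J$. If $\sN_q$ is contractible for all singular points $q\in Y_I$ of $S_I$, then $N(J)$ is contractible.
\end{lemma}

\begin{proof}
\emph{Restriction.} Let $\sigma\in N(J)$, and consider either of the t-structures $\PP(>\hf)$ and $\PP(\ge\hf)$. Suppose $E$ vanishes at the generic points of the curves in $J$. At those points $\tau^{>0}E\simeq(\tau^{\le0}E)[1]$, so both sides vanish by \eqref{eq_generic}. Hence the t-structure restricts to $\sD_q$ for every closed point $q\in Y_I$.

Put $A=\PP(\hf,\thf]$. The hearts $A\cap\sD_q$ have finite length. By Corollary \ref{cor_connected}, each is a shift of a standard heart, or of $\langle\sO_q\rangle$ if $q$ is smooth. The shift is zero by Lemma \ref{lem_level}(a). So $\sigma$ restricts to some $\sigma_q\in\sN_q$ for each singular $q$. This is continuous in $\sigma$. Indeed, for $V=\PP(>\hf)$ and $V'=\PP(\ge\hf)$, the neighbourhood $N[V,V']\cap N(J)$ of $\sigma$ maps to $N[V\cap\sD_q,V'\cap\sD_q]$.

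We obtain a local homeomorphism, equivariant for $\prod_q\Br_q$,
\[
\rho\colon N(J)\to M\coloneqq\{(Z,(\sigma_q))\mid Z(v)=-1,\ Z|_{K(\sD_q)}=Z_{\sigma_q}\}\simeq\C^J\times\prod_q\sN_q .
\]

\emph{A flow.} Let $\theta_J(E)$ be the sum of the coefficients of the curves of $J$ in $\ch_1(E)$. Let $M^+\subset M$ be the open set where $\im Z(\alpha)>0$ for all real roots with $\theta_J(\alpha)>0$, and let $N^+=\rho^{-1}M^+$. By \eqref{eq_generic}, $\theta_J\ge0$ on $\PP(\hf)$. So the flow $Z\mapsto Z+it\theta_J$, $t\ge0$, lifts to $N(J)$, keeping $A$ and $\PP(\hf)$ fixed. It preserves $N^+$ and moves every compact set into $N^+$. The same holds for $M^+\subset M$. Both inclusions are therefore homotopy equivalences, and it remains to show that $N^+\to M^+$ is bijective.

\emph{Surjectivity.} Translating a point of $M^+$, we may assume that each $\sigma_q$ is of some type $I_q$. Then $Z$ satisfies \eqref{eq_type} for $\bigcup_q I_q$. Lemma \ref{lem_chambers} provides a preimage, since the sheaves supported over $q$ form a Serre subcategory of its heart.

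\emph{Injectivity.} As $\rho$ is a local homeomorphism, it suffices to treat the dense set where $\im Z$ vanishes on no real root. Translating, we may assume that all $\sigma_q$ are of type $\emptyset$. Then $\omega\cdot\Gamma>0$ for all $\Gamma\in\sE$. Moreover $\sigma\in N(\sE)$, and $\sO_y\in A$ for all $y\in X$ over $p$.

By \eqref{eq_generic}, objects of $A$ lie in degrees $-1,0$ at the generic point of each curve. So a subobject of $\sO_y$ in $A$ lies in degree $0$ there, and has $\im Z\ge0$. Thus $\sO_y\in\PP(1)$. Write $\PP(0,1]=g\sB_\emptyset$ by Lemma \ref{lem_chambers}. Each $\sO_y$ is then of the form $g\sO_{y'}$. Every $y'$ occurs, since no non-zero object of $\sD_p$ is orthogonal to all the $\sO_y$. So $g$ permutes the skyscraper sheaves, and $gV_\emptyset=V_\emptyset$. Hence $\sigma$ is the pair $(Z,\sB_\emptyset)$.
\end{proof}

\subsection{The contraction}
We use the carrier lemma \cite[Lemma 10.1]{Bjo}. Suppose that each simplex $c$ of a complex is assigned a contractible subspace $K(c)$ of a given space, compatibly with inclusions. Then there is a continuous map taking each $c$ into $K(c)$, and any two such maps are homotopic.

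\begin{proof}[End of the proof of Theorem \ref{thm_local}]
By induction on the number of curves over $p$ and Lemma \ref{lem_parabolic}, every $N(J)$ is contractible. By the nerve lemma, so is every non-empty union of sets $N(\Gamma)$.

\emph{Step 1: a contractible complex.} Let $\Sigma$ be the simplicial complex whose vertices are the admissible pre-aisles, and whose simplices are the chains
\[
U_0\subset\dots\subset U_m\quad\text{with}\quad U_m\subset U_0[-1].
\]
Let $j_kU$ be the pre-aisle generated by $U$ and $V_\sE[k]$. Each $j_k$ is a simplicial map. The chains $j_kU_0\subset\dots\subset j_kU_i\subset j_{k-1}U_i\subset\dots\subset j_{k-1}U_m$ are simplices, and define a homotopy from $j_k$ to $j_{k-1}$. On a finite subcomplex, $j_k$ is the identity for $k\gg0$ and constant for $k\ll0$. So $\Sigma$ is contractible.

\emph{Step 2: a map $\Psi\colon\Sigma\to\sN_p$.} For a simplex $c$, let $\hat c$ be the set of normalized shifts of its vertices. All shifts of the vertices form a single chain. So $\hat c$ is a chain, and $U[1]\subset U'$ for all $U,U'\in\hat c$, the opposite inclusion being excluded by normalization.

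If all members of $\hat c$ are standard, put $K(c)=N[\min\hat c,\max\hat c]$. Otherwise, let $K(c)$ be the set of $\sigma$ such that $\PP(\hf,\thf)$ contains infinitely many points of some non-standard $U\in\hat c$.

In the first case, $K(c)$ is contractible by Lemma \ref{lem_interval}. In the second, let $U_1\subset\dots\subset U_l$ be the non-standard members. Apply Proposition \ref{prop_normal} to them in turn, starting each time from the previous normal form. We get $g_k\in\Br_p$ with $g_k^{-1}U_k$ in normal form $(I_k,R_k)$, where $I_1\supset\dots\supset I_l$, and $g_k^{-1}g_l$ fixes $\sO_y$ for $y$ outside the curves of $I_k$. By Lemma \ref{lem_points},
\[
K(c)=g_l\Bigl(\bigcup_k\ \bigcup_{\Gamma\notin I_k,\ \Gamma\not\subset R_k}N(\Gamma)\Bigr).
\]
This union is non-empty, hence contractible.

We check that $c'\subset c$ implies $K(c')\subset K(c)$. This is clear unless $K(c')=N[V,V']$ and $\hat c$ has a non-standard member $U$. In that case $U[1]\subset V$, and $V'\subset U$ by Lemma \ref{lem_dichotomy}. Translate so that $U$ is in normal form $(I,R)$. For $\sigma\in N[V,V']$ we have
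\[
\PP(\ge\hf)\subset U,\qquad\PP(\le\hf)\subset V^\perp\subset(V_I[1])^\perp .
\]
So \eqref{eq_generic} holds for any $\Gamma\notin I$ not contained in $R$, and $\sigma\in K(c)$. The carrier lemma now gives $\Psi$ with $\Psi(c)\subset K(c)$ for all $c$.

\emph{Step 3: spheres factor through $\Psi$.} Let $\varphi$ be a map from a sphere to $\sN_p$. Triangulate the sphere so that the image of each simplex $e$ has diameter less than $\frac14$ in the metric on slicings. Let $V_e$ be the intersection of the $\PP_\sigma(>\hf)$, and $V'_e$ the pre-aisle generated by the $\PP_\sigma(\ge\hf)$, for $\sigma\in\varphi(e)$. For any such $\sigma$, both lie between $\PP_\sigma(>\frac34)$ and $\PP_\sigma(>\frac14)$. So they are standard by Lemma \ref{lem_dichotomy}, and $V_e\subset V'_e\subset V_e[-1]$.

The assignment $e\mapsto V'_e$ defines a simplicial map $u$ from the barycentric subdivision to $\Sigma$. Both $\varphi$ and $\Psi u$ take $e$ into $N[V_e,V'_e]$. By Lemma \ref{lem_interval} and the carrier lemma they are homotopic, so $\varphi$ is null-homotopic by Step 1. Hence the manifold $\sN_p$ is contractible.
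\end{proof}

\section{Wall-crossing: the stability manifold}\label{sec_global}

We return to the global notation. From now on $p$ ranges over the singular points of $S$, and $S^\circ$ is the smooth locus.

\subsection{Restriction to the stacky points}

\begin{lemma}\label{lem_phase}
Let $\sigma\in\Stab^\circ(\sS)$. The $\sO_x$ with $x\in S^\circ$ all have the same phase. Any semistable object of the form $g\sO_y$, with $g\in\Br$ and $y\in X$, has this phase too.
\end{lemma}

\begin{proof}
Some stable factor of $\sO_X$ is non-zero at the generic point of $X$. Shifting it, we get a stable object $E$ such that $H^0(E)$ has positive rank. For $F=g\sO_y$, semicontinuity gives $\Hom(E,F)\ne0$, and Serre duality gives $\Hom(F,E[2])\ne0$. So if $F$ is semistable, then $\phi(E)\le\phi(F)\le\phi(E)+2$. The inequalities are strict for the stable objects $F=\sO_x$. Since $\phi(F)$ is determined modulo $2$ by $Z(v)$, the lemma follows.
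\end{proof}

Together with (F2), this shows that $\Stab^\circ(\sS)$ is open, and that the action of $\C$ identifies it with $\C\times\sN$. The group $\Br$ fixes the $\sO_x$, $x\in S^\circ$, so it acts on $\sN$.

HN factors of objects of $\sD_p$ need not lie in $\sD_p$. For this reason we restrict the heart of a stability condition, and not its slicing.

\begin{proposition}\label{prop_restrict}
Let $\sigma\in\sN$ have heart $\sA$. Then $\sigma_p=(Z,\sA\cap\sD_p)$ is a point of $\sN_p$, and depends continuously on $\sigma$. If each $\sigma_p$ is of type $I_p$, then $\sigma$ is of type $I=\bigcup_pI_p$.
\end{proposition}

\begin{proof}
As in Section \ref{sec_construction}, objects of $\sA$ lie in degrees $-1,0$ over $S^\circ$. A stable object of phase $1$ is either some $\sO_x$ with $x\in S^\circ$, or restricts on $S^\circ$ to a vector bundle shifted by $1$, possibly zero.

If $E$ vanishes on $S^\circ$, then $\tau_\sA^{>0}E\simeq(\tau_\sA^{\le0}E)[1]$ there. The left side lies in degrees $\ge0$ and the right side in degrees $<0$, so both vanish. Hence $\sA\cap\sD_p$ is a heart in $\sD_p$. Its subobjects are subobjects in $\sA$. So by (F3) it has HN filtrations, and its semistable objects have finite Jordan--H\"older filtrations. The classes of its stable objects are real roots or multiples of $v$. Since $Z$ is non-zero on them and $Z(v)=-1$, the support property holds.

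By Theorem \ref{thm_local}, $\sigma_p\in\sN_p[2k]$. By Lemma \ref{lem_chambers}, some $g\sO_y[2k]$ then lies in $\sA$. It has $Z=-1$, so it lies in $\PP(1)$. Lemma \ref{lem_phase} gives $k=0$.

For continuity, fix $0<\epsilon<\hf$. Subobjects and quotients in $\sA\cap\sD_p$ remain so in $\sA$. Therefore
\[
\PP_\sigma(>-\epsilon)\cap\sD_p\subset\PP_{\sigma_p}(>-\epsilon),\qquad
\PP_\sigma(\le\epsilon)\cap\sD_p\subset\PP_{\sigma_p}(\le\epsilon).
\]
So for $\sigma'$ near $\sigma$, the aisle of $\sigma'_p$ lies between $\PP_{\sigma_p}(>\epsilon)$ and $\PP_{\sigma_p}(>-\epsilon)$. The same is true of the small deformation of $\sigma_p$ with the central charge of $\sigma'_p$. By Lemma \ref{lem_unique}, this deformation is $\sigma'_p$.

Finally, suppose that each $\sigma_p$ is of type $I_p$. A simple sheaf $F$ on $\sS_I$ over $p$ is simple in $\sA\cap\sD_p$, and lies in $\PP(1)$. Its stable factors have ranks $\le0$ with sum zero. So each is supported over a single point of $S$. A stable subobject of $F$ in $\PP(1)$ therefore lies in $\sA\cap\sD_p$, and equals $F$.
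\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_chambers} and Proposition \ref{prop_restrict}, every $\sigma\in\sN$ has a $\Br$-translate of some type $I$. So (i) follows from Theorem \ref{thm_typeI}. In particular $\Omega$ is the image of $\sN$, and is open in the hyperplane $Z(v)=-1$.

Let $M$ be the space of tuples $(Z,(\sigma_p))$, where $Z\colon\Lambda\to\C$ has $Z(v)=-1$ and $\sigma_p\in\sN_p$ has central charge $Z|_{K(\sD_p)}$. Let $M_\Omega\subset M$ be the open set where $Z\in\Omega$. Restriction gives an equivariant local homeomorphism
\[
\sN\longrightarrow M_\Omega .
\]
It is injective. Indeed, two points with the same image become of the same type $I$ after a common translation, and then agree by Theorem \ref{thm_typeI}. For surjectivity, take $(Z,(\sigma_p))\in M_\Omega$ and any $\tau\in\sN$ with charge $Z$. By Theorem \ref{thm_Bri}, some $g\in\Br$ has $g\tau_p=\sigma_p$ for all $p$. As $W$ acts freely on $\prod_p\Omega_p$, the element $g$ acts trivially on $\Lambda$. So $g\tau$ is a preimage. Thus $\sN\simeq M_\Omega$, and $\sN\to\Omega$ is the pull-back of the covering $\prod_p\sN_p\to\prod_p\Omega_p$.

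We show that $M_\Omega$ is contractible. Fix $H\in\Amp(S)$. The group $W$ acts on $\omega$ through the finite Weyl groups, and commutes with the translations $w\mapsto w+s$ and $\omega\mapsto\omega+tH$. Let $\sK=W\cdot\bigcup_I\Amp(S_I)$. This set is open, being the projection of $\Omega$, and is preserved by adding $tH$ for $t\ge0$. Every class has a translate which is relatively ample on some $S_I\to S$. So every compact set of classes is moved into $\sK$ for $t\gg0$.

Next, a point of $M$ with $\omega\in\sK$ lies in $M_\Omega$ as soon as
\begin{equation}\label{eq_explicit}
\re w>\frac{(\im w+\omega\cdot B)^2}{2\omega^2}-\frac{B^2}2 .
\end{equation}
To see this, note that \eqref{eq_explicit} says that $\ker Z$ is negative definite for the quadratic form $\ch_1^2-2\rk\ch_2$. This form equals $\chi(\sO_X)\rk(E)^2-\chi(E,E)$, so it is $W$-invariant. We may thus assume that $\omega\in\Amp(S_I)$ and $B\in\al_I$, and apply \eqref{eq_BG}.

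The space $M\simeq\NS(S)_\C\times\C\times\prod_p\sN_p$ is contractible by Theorem \ref{thm_local}. So a sphere in $M_\Omega$ bounds a ball in $M$. Choose $t$ with $\omega+tH\in\sK$ on the ball, and then choose $s\gg0$. Move the sphere by raising $\re w$ by $s$, and then adding $t'H$ to $\omega$ for $0\le t'\le t$. By the definition of $\Omega$ and \eqref{eq_explicit}, it stays in $M_\Omega$, and the translated ball lies in $M_\Omega$. This proves (ii).

For (iii), $\sN\to\Omega/W$ is a connected covering, pulled back from the universal covering $\prod_p\sN_p\to\prod_p\Omega_p/W_p$. So its deck group is the product of the affine braid groups. This product surjects onto $\Br$ by \cite{ST}. By Theorem \ref{thm_Bri}, the composite map to the deck group is an isomorphism.
\end{proof}

\subsection{Irregular orbisurfaces}
We use the following openness result of Abramovich and Polishchuk \cite[\S3 and Proposition 5.0.1]{AP}. Suppose that $\sigma$ is \emph{rational}, meaning that $Z(\Lambda)\subset\Q+i\Q$. Let $T$ be a smooth curve and $E\in D^b(\Coh(X\times T))$. If one fibre $E_{t_0}$ lies in the heart of $\sigma$, then so does $E_t$ for general $t$. Multiplying $Z$ by $-1/Z(E_{t_0})$, we see that if $E_{t_0}$ is semistable, then the general $E_t$ is semistable of the same phase.

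\begin{proof}[Proof of Theorem \ref{thm_irregular}]
Let $x\in S^\circ$, and suppose first that $\sigma$ is rational. Assume that the HN filtration of $\sO_x$ is represented by complexes and chain maps on a closed subscheme $Y\subset X$. Let $(L_t)_{t\in T}$ be a family of line bundles on $Y$ with $L_{t_0}$ trivial. For general $t$, the filtration tensored with $L_t$ is again an HN filtration of $\sO_x$. By uniqueness, every cohomology sheaf $G$ of every HN factor satisfies
\begin{equation}\label{eq_invariant}
G\otimes L_t\simeq G\quad\text{for general }t .
\end{equation}

First take $Y=X$, and a non-constant family in $\Pic^0(X)$. Taking determinants in \eqref{eq_invariant} shows that $G$ has rank zero. The filtration is therefore supported on a curve. It can be represented by complexes of sheaves supported on that curve, so we may take for $Y$ an infinitesimal neighbourhood of it.

Suppose that the support of $G$ contains a non-exceptional curve. Its normalization $\tilde\Gamma$ has positive genus, by hypothesis. The map $\Pic^0(Y)\to\Pic^0(\tilde\Gamma)$ is surjective \cite[\S9.2]{BLR}, so we can choose $L_t$ non-constant on $\tilde\Gamma$. Pull \eqref{eq_invariant} back to $\tilde\Gamma$, divide by torsion, and take determinants. This shows that a fixed power of $L_t|_{\tilde\Gamma}$ is trivial for general $t$, a contradiction.

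So the HN factors have finite support in $S$. By the orthogonality of the $\sD_q$, they all lie in $\sD_x$, and are thus shifted sheaves. Let $F[k]$ be the first and $F'[k']$ the last. The non-zero maps $F[k]\to\sO_x$ and $\sO_x\to F'[k']$ give $k\le0\le k'$. Since $\Hom(F,F')\neq0$, we get $\phi(F[k])\le\phi(F'[k'])$. Hence there is only one factor, and $\sO_x$ is semistable.

Rational stability conditions are dense, so $\sO_x$ is semistable for every $\sigma$. Suppose it had a proper non-zero subobject of the same phase. As $v$ is primitive, the class of this subobject is not proportional to $v$. A small deformation of $Z$ would then destabilize $\sO_x$. So $\sO_x$ is always stable.
\end{proof}

\subsection{Comparison with the Lim--Rota family}
Suppose that $S$ has one singular point $p$, with stabilizer $G$ of order $N$, and let $H$ be an ample divisor on $S$. Write $\ch_2^\sS$ for the second Chern character on the stack, and $\iota\colon BG\to\sS$ for the residual gerbe. The central charge of \cite{LR} is
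\[
Z_{w,\gamma}=-\ch_2^\sS+\,w\rk+\,\gamma\delta+iH\cdot\ch_1,\qquad
\delta(E)=\frac1N\sum_{g\ne1}\frac{\Tr(g\mid\mathbf L\iota^*E)}{2-\Tr g},
\]
where $\gamma\in\R$ and $\Tr g$ is the trace in $\mathrm{SL}_2$. For $\rho$ irreducible, put
\[
\delta_\rho=\frac1{N\dim\rho}\sum_{g\ne1}\frac{\Tr\rho(g)}{2-\Tr g}.
\]

\begin{corollary}\label{cor_LR}
The pair $(Z_{w,\gamma},\Coh^{-\im w}(\sS))$ is a stability condition if and only if
\[
-1<\gamma<\frac1{N-1}\qquad\text{and}\qquad
\re w>\inf_{\epsilon>0}\ \sup_{|\mu(F)+\im w|\le\epsilon}\frac{\ch_2^\sS(F)-\gamma\delta(F)}{\rk F},
\]
where $F$ ranges over the $\mu$-semistable vector bundles on $\sS$. The second condition holds whenever
\begin{equation}\label{eq_LR}
\re w>\frac{(\im w)^2}{2H^2}-\min_\rho\gamma\delta_\rho .
\end{equation}
\end{corollary}

\begin{proof}
We have $Z_{w,\gamma}(v)=-1$, so $Z_{w,\gamma}=Z_{B,H,w'}$ for some $B$ and $w'$ with $\im w'=\im w$. The Koszul resolution of $\sO_p$ and the orthogonality of characters give, as in \cite[\S2.4]{LR},
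\[
-Z_{w,\gamma}(\sO_p)=\frac{1-\gamma(N-1)}N,\qquad
-Z_{w,\gamma}(\sO_p\otimes\rho)=\frac{(1+\gamma)\dim\rho}N\quad(\rho\ne\mathbf 1).
\]
So the condition on $\gamma$ says that $B\in\al_\sE$. Passing to the double dual then does not decrease $\ch_2^\sS-\gamma\delta$, so the condition on $w$ says that $\re w'>\Phi_\sE(B,H,-\im w)$. If the pair is a stability condition, it is of type $\sE$, because simple sheaves are simple in its heart. The equivalence now follows from Theorem \ref{thm_typeI}.

For a semistable bundle $F$, Bogomolov's inequality on the stack \cite[Proposition 4.2.4]{Lie} and the Hodge index theorem give $\ch_2^\sS(F)/\rk F\le\mu(F)^2/2H^2$. Moreover $\delta(F)/\rk F$ is a convex combination of the $\delta_\rho$. This proves the last assertion.
\end{proof}

\begin{remark}
For $-1<\gamma\le0$ and $\im w=0$, the bound \eqref{eq_LR} is sharp on every $\sS$, as $F=\sO_\sS$ shows. In the arXiv text of \cite{LR}, the role of $\min_\rho\delta_\rho$ is played by $\delta_{\mathbf 1}-\frac{N-1}N$. For cyclic $G$ and the character $\rho_k$ of weight $k$, one has $\delta_{\rho_k}=\delta_{\mathbf 1}-\frac{k(N-k)}{2N}$. So that number is not a lower bound for the $\delta_\rho$ once $N\ge8$. We have not used the estimates of \cite{LR}.
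\end{remark}

\end{document}
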